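# Hamiltonian graphs have no chromatic roots in (1,2)

Claude

*Autonomous unpublished manuscript*

### with an application to the graphical scattering equations

**Abstract.** We prove Thomassen's 1996 conjecture that the chromatic polynomial of a Hamiltonian graph has no root in $(1,2)$. We also prove its strengthening by Dong and Koh: the same holds for every connected graph in which deleting a nonempty independent set $S$ leaves at most $|S|$ components. For these graphs, this determines the sign of the Euler characteristic conjectured to count solutions of the graphical scattering equations. We prove that counting conjecture for all graphs without an independent cutset.

## 1. Introduction

Let $G$ be a finite simple graph on $n$ vertices, with chromatic polynomial $P_G(t)$. Betti, Borovik, Finkel, Sturmfels and Zacovic [1] study the critical points of the scattering potential $\sum_{ij\in G}s_{ij}\log(x_i-x_j)$. Their Conjecture 7.1 gives a formula for the maximum likelihood degree $\mu(G)$.

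For non-bipartite $G$, Yang [13] showed that their formula is the absolute value of
$$\chi(M_{0,G})=\tfrac12P_G'(2),\qquad M_{0,G}=\{x\in(\mathbb P^1)^n: x_i\ne x_j\text{ for }ij\in G\}/\mathrm{PGL}_2 .$$
The expected number of critical points is $(-1)^{n-3}\chi(M_{0,G})$. Its positivity is a question about the sign of $P_G$ just to the left of $2$. The sign of $P_G$ on $(1,2)$ is an old problem in graph theory.

### Previous results

No graph has a chromatic root in $(1,32/27]$ (Jackson [6]), and chromatic roots are dense in $[32/27,\infty)$ (Thomassen [11]). Thomassen [10] conjectured that Hamiltonian graphs have no chromatic root in $(1,2)$; see also [7, Conjecture 6].

Write $c(\cdot)$ for the number of components. A connected graph is **$\alpha$-tough** if $c(G-S)\le|S|$ for every nonempty independent set $S$. Hamiltonian graphs and 1-tough graphs are $\alpha$-tough. Dong and Koh [4] conjectured that $\alpha$-tough graphs have no chromatic root in $(1,2)$; see also [9, Conjecture 9]. Both conjectures are listed as open in [3, §3.7].

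To my knowledge, the best zero-free interval known for all Hamiltonian graphs was $(1,1.29559\ldots]$, due to Thomassen [12]. The full interval was known for special classes, including plane triangulations [2] and graphs with a spanning 2-tree [4]. Royle [9] showed that being 3-connected and non-bipartite is not enough. The counting conjecture of [1] was known for graphs with a universal vertex [1, 13].

### New results

**Theorem A.** *Let $G$ be $\alpha$-tough, with $n\ge2$ vertices. Then $(-1)^nP_G(t)/(t(t-1))$ is a sum of products $(t-1)^a(2-t)^b$ with $a,b\ge0$. In particular,*
$$(-1)^nP_G(t)>0\qquad\text{for }1<t<2 .$$
*If $G$ is also 3-connected, then $(-1)^nP_G(t)\ge t(t-1)(2-t)(3-t)$ on $[1,2]$, so $2$ is at most a simple root.*

This proves the conjectures of Thomassen and of Dong and Koh. It follows from a statement about all 2-connected graphs. Call a proper coloring **good** if $c(G-S)\le|S|$ for every nonempty monochromatic set $S$. Let $P^{\rm good}_G(t)$ be the polynomial counting good $t$-colorings.

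**Theorem B.** *If $G$ is $K_2$ or 2-connected, then $(-1)^nP^{\rm good}_G(t)/(t(t-1))$ is a sum of products $(t-1)^a(2-t)^b$. If $G$ is 3-connected, this remains true after subtracting $(2-t)(3-t)$.*

An $\alpha$-tough graph has no cut vertex, and all its proper colorings are good. So Theorem B implies Theorem A.

For the scattering equations, let $\varphi:M_{0,G}\to(\mathbb C^*)^r$ be the map given by the generalized cross-ratios of [1, §5]. Let $\mathcal M_G$ be the closure of its image.

**Theorem C.** *Let $G$ be connected and non-bipartite, with $n\ge4$. Put $\nu(G)=\frac12(-1)^{n-3}P_G'(2)$.*

1. *If $G$ is $\alpha$-tough, then $\nu(G)\ge0$. If it is also 3-connected, then $\nu(G)\ge1$.*
2. *The map $\varphi$ is finite if and only if $G$ has no independent cutset. In that case a generic scattering potential has exactly $\nu(G)$ critical points on $M_{0,G}$, counted with multiplicity, and Conjecture 7.1 of [1] holds for $G$.*
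3. *If $G$ has a spanning 2-tree, then $\mu(G)=\nu(G)$. In particular the bipyramid has $\mu(G)=n-4$, as conjectured in [1, Conjecture 8.7].*

We do not settle Conjecture 7.1 for graphs that have an independent cutset.

### The idea

Deletion and contraction destroy toughness, which is why we count only good colorings. The colorings in which an independent set $S$ is monochromatic factor over the components of $G-S$, with relative sign $(-1)^{c(G-S)-|S|}$. When $c(G-S)=|S|$, these colorings have the right sign and may be discarded. Once enough have been discarded, deletion–contraction preserves goodness. The main work is to discard them in a workable order. The uncrossing arguments are modeled on those for barriers in matching theory [8].

## 2. Tight sets

A **block** is $K_2$ or a 2-connected graph. In Sections 2–6, $G=(V,E)$ is a block. We write $\Gamma(v)$ for the set of neighbors of $v$, and $S+v$ for $S\cup\{v\}$. Parallel edges created by identifications are merged.

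For nonempty $S\subseteq V$ put
$$f(S)=f_G(S)=c(G-S)-|S| .$$

- A nonempty independent set is **bad** if $f(S)>0$.
- A **face** is an independent set with no bad subset.
- A **tight** set is a nonempty face with $f(S)=0$. It is **nontrivial** if $|S|\ge2$.
- An **atom** is a minimal nontrivial tight set.

Singletons are tight. A coloring is good exactly when its color classes are faces.

**Lemma 2.1.** *If $A\cup B$ is independent and $A\cap B\neq\emptyset$, then*
$$f(A\cup B)+f(A\cap B)\ge f(A)+f(B).$$
*Hence two intersecting tight subsets of a face have tight union and tight intersection.*

*Proof.* Let $\delta(S)$ be the set of edges meeting $S$. For independent $S$ we have $c(G-S)+|S|=n-\mathrm{rk}(E\setminus\delta(S))$, where $\mathrm{rk}$ is the rank in the cycle matroid. On subsets of an independent set, $\delta$ preserves unions and intersections. Now use submodularity of rank. ∎

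For disjoint sets $S$ and $T$, say that $S$ **splits** $T$ if $T$ meets at least two components of $G-S$.

**Lemma 2.2.** *Let $T$ be tight, and let $C_1,\dots,C_k$ be the components of $G-T$, so $k=|T|$.*

(a) *Each $G-C_l$ is connected.*

(b) *Let $S$ be a tight set or a minimal bad set, disjoint from $T$. Suppose one of $S,T$ splits the other. Then each splits the other, $S$ is tight, and every nonempty $S\cap C_l$ is tight. The number of nonempty sets $S\cap C_l$ equals the number of components of $G-S$ meeting $T$.*

*Proof.* First let $S$ be any set disjoint from $T$ that meets exactly $h\ge1$ of the $C_l$. Let $P_1,\dots,P_p$ be the nonempty intersections of $T$ with the components of $G-S$. We claim that $p\le h$.

We may assume $p\ge2$. Each of the $k-h$ components $C_l$ missed by $S$ has all its neighbors in a single $P_a$. If $d_a$ of them belong to $P_a$ in this way, then $0\ge f(P_a)\ge d_a+1-|P_a|$. Summing gives $k-h\le k-p$, which is the claim. Taking $S=C_l$ proves (a).

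Put $S_l=S\cap C_l$. By (a), exactly one component of $G-S_l$ meets $T$. The others, as $l$ varies, are exactly the components of $G-S$ that miss $T$. Hence
$$f(S)=p-h+\sum_{S_l\ne\emptyset}f(S_l).$$
In (b) we have $h\ge2$, so each $S_l$ is a face. Since $f(S)\ge0$, we get $p=h$ and $f(S)=f(S_l)=0$. ∎

Two disjoint tight sets **cross** if they split each other. The **parts** of one are its nonempty intersections with the components left by deleting the other. Parts are tight.

Thus, if an atom $I$ crosses a tight set $N$, the parts of $I$ are singletons and $N$ meets every component of $G-I$. In particular, *crossing atoms have the same size.*

**Lemma 2.3.** *Let $I$ be an atom with $|I|\ge3$ that crosses a tight set $N$.*

(a) *For $s\in I$, the set $N+s$ is not a face.*

(b) *If $C$ is a component of $G-I$ and $N\cap C=\{v\}$, then $I+v$ is not a face, and $v$ is determined by $I$ and $C$.*

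(c) *If $N$ is an atom, it crosses every tight set containing $I$.*

*Proof.* If $s\in I$ has neighbors in $d$ components of $G-I$, then $0>f(I-s)=2-d$, so $d\ge3$. Also, every component of $G-I$ has at least three neighbors in $I$, since otherwise $I$ contains a tight pair.

(a) Suppose $N+s$ is independent. The component of $G-N$ containing $s$ contains no other vertex of $I$. Deleting $s$ therefore breaks it into at least three components, so $f(N+s)\ge1$.

(b) Every path through $C$ between two vertices of $I$ contains $v$. Fix a tree with exactly three leaves, all in $I$, whose other vertices lie in $C$. Then $v$ must be its branch vertex. If $I+v$ is independent, then $C-v$ has at least three components, so $f(I+v)\ge1$.

(c) The parts of $N$ are singletons. By (b), a face containing $I$ is disjoint from $N$. It is split by $N$ because $I$ is. ∎

**Lemma 2.4.** *Let $F$ be a set of tight pairs, and form $G^+$ by adding them as edges. The faces of $G^+$ are the faces of $G$ containing no pair of $F$. The tight sets of $G^+$ are the tight sets of $G$ that neither contain nor cross a pair of $F$. Deleting such a set leaves the same components in both graphs.*

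*Proof.* We have $f_{G^+}(S)\le f_G(S)$, with equality exactly when $S$ splits no pair of $F$. By Lemma 2.2(b), a minimal bad set of $G$ splits no tight pair. The assertions follow. ∎

In particular, atoms of size at least three remain atoms in $G^+$.

## 3. The inductive statement

Put $q=t-1$. Let $\mathcal P$ be the set of finite sums, possibly empty, of products $q^a(1-q)^b$. It is closed under addition and multiplication. Write $g\succeq h$ if $g-h\in\mathcal P$.

All sets $X$ of proper $t$-colorings below are defined by conditions on the partition into color classes. So $|X|$ is a polynomial in $t$ divisible by $t(t-1)$. The **weight** of $X$ is
$$w(X)=\frac{(-1)^n|X|}{t(t-1)} .$$
A vertex set is **on** in a coloring if it is monochromatic, and **off** otherwise.

A **system** $(G,\mathcal A,\mathcal N)$ consists of a block $G$, a set $\mathcal A$ of **forbidden** atoms, and a set $\mathcal N$ of nontrivial tight sets, called **marked**. We require that no marked set crosses a member of $\mathcal A\cup\mathcal N$.

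A **cell** is the set of good colorings in which all forbidden atoms are off and each marked set has a prescribed state, on or off. The cell in which all marked sets are off is denoted $X(G,\mathcal A,\mathcal N)$.

A nontrivial tight set is **$z$-centered** if all its nontrivial tight subsets contain the vertex $z$. A system is **admissible** if one of the following holds:

- **(I)** Some vertex $y$ lies in every marked set.
- **(II)** There are vertices $u,y$ such that every marked set is $u$-centered or $y$-centered.

**Theorem 3.1.** *Every cell of an admissible system has weight in $\mathcal P$.*

The case $\mathcal A=\mathcal N=\emptyset$ is the first assertion of Theorem B. We use induction on $n$. **Until the end of Section 6, assume Theorem 3.1 for blocks with fewer than $n$ vertices.**

### Cutting along a tight set

Let $T$ be a nontrivial tight set, and let $C_1,\dots,C_k$ be the components of $G-T$. Form $G_l$ from $G[C_l\cup T]$ by identifying $T$ to a single vertex $\rho$. For any set $J$ write $J_l=J\cap C_l$. Counting components gives
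$$f_{G_l}(J_l)=f(J_l),\qquad f_{G_l}(J_l+\rho)=f(T\cup J_l),\qquad f(T\cup J)=\sum_l f(T\cup J_l).\tag{1}$$
The first identity is for $J_l\neq\emptyset$, and it uses Lemma 2.2(a). Applied to single vertices, (1) shows that each $G_l$ is a block. Each has fewer than $n$ vertices, and $\sum_l|V(G_l)|=n$.

**Lemma 3.2.** *A proper coloring in which $T$ is on is good if and only if it induces a good coloring of every $G_l$.*

*Proof.* "Only if" follows from (1). Conversely, let $B$ be a monochromatic minimal bad set. If $B$ meets $T$, then $f(B\cup T)\ge1$ by Lemma 2.1. By (1), some $B_l+\rho$ is then bad. If $B$ misses $T$, then it lies in one $C_l$ by Lemma 2.2(b), and it is bad in $G_l$. ∎

This has two consequences.

**Products.** Let $X_l$ be a set of good colorings of $G_l$ for each $l$. Let $X$ consist of the colorings of $G$ in which $T$ is on and which induce a member of each $X_l$. Then $|X|=t\prod_l(|X_l|/t)$, so
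$$w(X)=q^{k-1}\prod_l w(X_l).\tag{2}$$

**Twists.** Suppose $T$ is on. A *twist along $T$* permutes, on one component $C_l$, the $q$ colors different from the color of $T$. Twists preserve goodness. They also preserve the state of any set that meets $T$ or lies in a single $C_l$.

Let $Y$ be a twist-invariant set of colorings in which $T$ is on. Suppose that $z_l\in C_l$, for $l=1,\dots,k$, never has the color of $T$ in $Y$. Averaging over twists gives
$$w(Y)=q^{k-1}\,w\bigl(\{x\in Y:\{z_1,\dots,z_k\}\text{ is on}\}\bigr).\tag{3}$$

### Induced systems

Now let $(G,\mathcal A,\mathcal N)$ be a system, and suppose $T$ crosses no member of $\mathcal A\cup\mathcal N$. Each member $Z$ **induces** sets in the graphs $G_l$ as follows.

- If $Z\cap T=\emptyset$, then $Z$ lies in one $C_l$, and it induces itself in $G_l$.
- If $Z$ meets $T$ and $Z\cup T$ is not a face, it induces nothing. It is off in every good coloring in which $T$ is on.
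- If $Z$ meets $T$ and $Z\cup T$ is a face, it induces $Z_l+\rho$ for each $l$ with $Z_l\neq\emptyset$. When $T$ is on, $Z$ is on exactly when all these sets are on.

In the third case $Z\cup T$ is tight by Lemma 2.1, so each $Z_l+\rho$ is tight by (1). Moreover, for $J\subseteq Z_l$,
$$J+\rho\text{ tight in }G_l\quad\Longrightarrow\quad (Z\cap T)\cup J=Z\cap(T\cup J)\text{ tight in }G.\tag{4}$$

Let $\mathcal A_l$ and $\mathcal N_l$ be the families induced in $G_l$ by $\mathcal A$ and $\mathcal N$.

**Lemma 3.3.** *Each $(G_l,\mathcal A_l,\mathcal N_l)$ is a system, and it is admissible if $(G,\mathcal A,\mathcal N)$ is. If all the induced systems are admissible, then every cell $X$ of $(G,\mathcal A,\mathcal N)$ satisfies*
$$w(\{x\in X: T\text{ is on}\})\succeq0 .$$

*Proof.* By (1) and (4), an atom induces at most one set, and that set is an atom.

Next we check crossings. Two induced sets containing $\rho$ intersect. Two that avoid $\rho$ cross in $G_l$ only if they cross in $G$. Finally, suppose $W\subseteq C_l$ is disjoint from $Z_l+\rho$, and one of $W,Z$ is marked. Then $W$ splits neither $Z$ nor $T$. Since $Z$ meets $T$, it does not split $Z\cup T$. Hence we have systems.

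Under (I), the induced marked sets all contain $y$ if $y\in C_l$, and all contain $\rho$ otherwise. For (II), let $Z$ be $z$-centered. By (1) and (4), the set it induces in $G_l$ is $z$-centered if $z\in C_l$, and $\rho$-centered otherwise. So admissibility is inherited.

If $T$ contains a forbidden atom, the displayed set is empty. Otherwise it is a disjoint union of products of cells of the induced systems. Apply (2) and the induction hypothesis. ∎

## 4. An exchange lemma

Lemma 3.3 lets us discard the colorings in which an uncrossed atom is on. The next lemma treats an atom that is crossed by marked sets. It trades the conditions on those sets for a condition on the atom.

**Lemma 4.1.** *Let $(G,\mathcal A,\mathcal N)$ be admissible, with $y$ as in (I) or (II). Let $I$ be an atom crossing no member of $\mathcal A$. Let $\mathcal N_\times$ be the family of marked sets crossing $I$, and put $\mathcal N_0=\mathcal N\setminus\mathcal N_\times$. In case (II), assume that all members of $\mathcal N_\times$ are $y$-centered.*

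*Let $C_1,\dots,C_k$ be the components of $G-I$. Suppose that $y\in C_1$, and that there are vertices $v_l\in C_l$ for $2\le l\le k$ such that:*

1. *each $N\in\mathcal N_\times$ has the form $M_N\cup\{v_2,\dots,v_k\}$ with $y\in M_N\subseteq C_1$;*
2. *no set $I+v_l$ is a face, and no set $N+s$ with $N\in\mathcal N_\times$ and $s\in I$ is a face.*

*Then*
$$w(X(G,\mathcal A,\mathcal N))\succeq w(X(G,\mathcal A\cup\{I\},\mathcal N_0)).$$

*Proof.* Inside $X_0=X(G,\mathcal A,\mathcal N_0)$ define three sets of colorings.

- $U$: some $N\in\mathcal N_\times$ is on.
- $W$: the set $I$ is on, and some $M_N$ is on with a color different from that of $I$.
- $B$: the set $I$ is on, and some $N\in\mathcal N_\times$ is on.

We first show that
$$w(U)=q^{k-1}w(B)=w(W).$$

Partition $U$ according to which members of $\mathcal N_\times$ are on. In each class choose one such member $N$. The class is invariant under twists along $N$, because $N$ crosses no member of $\mathcal A\cup\mathcal N$. The vertices of $I$ lie one in each component of $G-N$, and by hypothesis 2 they never have the color of $N$. So (3) gives the first equality.

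The set $W$ is invariant under twists along $I$. In $W$, none of $y,v_2,\dots,v_k$ has the color of $I$. The subset of $W$ where these vertices share a color is $B$. So (3) gives the second equality.

Since $X(G,\mathcal A,\mathcal N)=X_0\setminus U$, the difference of the two weights in the lemma is $w(\Omega)$, where
$$\Omega=\{x\in X_0: I\text{ is on}\}\setminus W .$$

To show $w(\Omega)\succeq0$, modify $(G,\mathcal A,\mathcal N_0)$ in two ways. First, discard every member that meets both $I$ and $\{v_2,\dots,v_k\}$. By hypothesis 2, such a set is off in every good coloring in which $I$ is on. Second, mark all nontrivial sets $M_N$. They are tight by Lemma 2.2, and they all contain $y$. Call the result $\Sigma$.

Let $Z$ be a surviving member of $\mathcal A\cup\mathcal N_0$ that is disjoint from $M_N$. We claim that $Z$ does not split $M_N$, and that if $Z\cap I=\emptyset$, it does not split $M_N\cup I$.

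- Suppose $Z$ contains some $v_l$. Then $Z$ misses $I$, so $Z\subseteq C_l$. Lemma 2.2(a) gives the claim.
- Otherwise $Z$ misses $N$, so it lies in one component $D$ of $G-N$. The graph $G-D$ is connected and contains $M_N$ and a vertex of $I$. Since $Z$ does not cross $I$, the claim follows.

Thus $\Sigma$ is a system. It is admissible, because the new marked sets contain $y$, and in case (II) they are $y$-centered.

Next, if $M_N\cup I$ is a face, then it is tight. Indeed, deleting it leaves the components $C_2,\dots,C_k$ and the $|M_N|-1$ components of $G-M_N$ that miss $I$. It also leaves at least two more: two vertices of $I$ have neighbors in $C_1\setminus M_N$, and $N$ separates those two vertices. So $f(M_N\cup I)\ge0$.

Now intersect $\Omega$ with a cell of $\Sigma$, regarding a singleton $M_N$ as always on. If no $M_N$ is on in the cell, the intersection is the part of the cell where $I$ is on. If some $M_N$ is on, it is the part where $M_N\cup I$ is on, because all the sets $M_N$ contain $y$. In both cases the intersection is empty or Lemma 3.3 applies. Hence $w(\Omega)\succeq0$. ∎

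## 5. Forbidding atoms

Suppose two atoms $A,B$ cross in a 3-connected graph. A component of $G-A-B$ would have at most one neighbor in $A$ and at most one in $B$. So there is no such component, and
$$G\text{ is bipartite with sides }A\text{ and }B.\tag{5}$$

For 3-connected $G$ we define **saturated** families of atoms. If $G$ is bipartite and both sides are atoms, a saturated family consists of all atoms except one of the two sides. Otherwise it consists of all atoms.

A system is **pair-free** if every forbidden atom has at least three vertices. When studying $X(G,\mathcal A,\mathcal N)$, we always discard marked sets that contain a forbidden atom, since they are automatically off.

In a pair-free system, call an atom a **candidate** if it is a pair or lies in a marked set. A candidate is not in $\mathcal A$. It also crosses no member of $\mathcal A$. For pairs this holds because crossing atoms have equal size, and for larger atoms it follows from Lemma 2.3(c).

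Suppose an atom $I\notin\mathcal A$ crosses no member of $\mathcal A\cup\mathcal N$. To **forbid** $I$, discard the marked sets containing it. Then add $I$ to $\mathcal A$ if $|I|\ge3$, or add it to $G$ as an edge if $|I|=2$.

By Lemma 2.4 the result is a pair-free system, and conditions (I) and (II) are preserved. Its cell $X$ consists of the colorings in the old cell $X$ in which $I$ is off. Any sequence of such steps terminates. If an edge is added, its ends still form a 2-cut, so the new graph is not 3-connected.

**Proposition 5.1.** *Let $(G,\mathcal A,\mathcal N)$ be admissible and pair-free, with $n$ vertices, and let $X=X(G,\mathcal A,\mathcal N)$.*

(a) *If $G$ is not 3-connected, then $w(X)\succeq0$.*

(b) *If $G$ is 3-connected, then $w(X)\succeq w(X(G,\mathcal A^*,\emptyset))$ for some saturated $\mathcal A^*$.*

*Proof.* We use two moves. A *simple move* forbids an atom $I\notin\mathcal A$ that crosses no member of $\mathcal A\cup\mathcal N$. An *exchange move* takes a candidate $I$ satisfying the hypotheses of Lemma 4.1, discards $\mathcal N_\times$, and forbids $I$. By Lemmas 3.3 and 4.1, each move lowers $w(X)$ by an element of $\mathcal P$. So we may assume that no move is possible.

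**Step 1: $\mathcal N$ is empty.** Suppose not. Since no simple move is possible, every candidate crosses a marked set. We will find an exchange move.

In case (I), consider all candidates. They avoid $y$, since each is disjoint from some marked set.

In case (II), interchange $u$ and $y$ if necessary so that some marked set is $u$-centered. Consider only the candidates containing $u$; there is at least one. Every marked set crossing such a candidate is $y$-centered, so these candidates also avoid $y$.

Among the candidates considered, choose $I$ so that the component $C_1$ of $G-I$ containing $y$ is as large as possible. Let $N$ be a marked set crossing $I$.

Every part $N\cap C_l$ with $l\ge2$ is a singleton. In case (II), this holds because $N$ is $y$-centered. In case (I), a nontrivial part would contain a candidate. By Lemma 2.2(a), the component of $y$ after deleting that candidate would contain $C_1\cup I$, contrary to the choice of $I$.

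If $|I|\ge3$, Lemma 2.3 now gives both hypotheses of Lemma 4.1.

Suppose $I=\{s,s'\}$, with $s=u$ in case (II). Let $c_1,\dots,c_m$ be the vertices of $C_2$ that lie on all $s$–$s'$ paths through $C_2$, in order from $s$. The vertex in $N\cap C_2$ is one of them.

If $m\ge2$, then $s$ and $c_2$ are nonadjacent, and $G-\{s,c_2\}$ has exactly two components. One contains $c_1$ and the other contains $C_1+s'$; a third would give an $s$–$s'$ path through $C_2$ avoiding $c_1$. So $\{s,c_2\}$ is a candidate contradicting the choice of $I$. Hence $m=1$. Put $v=c_1$.

We claim that neither $\{s,v\}$ nor $\{s',v\}$ is a face. If one were, it would be a tight pair, cutting off a component $D\subset C_2$. In case (I) this contradicts the choice of $I$. In case (II) the pair is a candidate, so it crosses a marked set $Z$. The part $Z\cap D$ is not a singleton, since $m=1$. It is therefore a nontrivial tight subset of $Z$ avoiding both $u$ and $y$, which is impossible.

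Thus the hypotheses of Lemma 4.1 hold with $v_2=v$. In all cases an exchange move is possible, a contradiction.

So $\mathcal N=\emptyset$. Every atom outside $\mathcal A$ now crosses a member of $\mathcal A$. In particular, there are no tight pairs.

**Step 2: $G$ is not 3-connected.** For $K_2$ and $K_3$ the weights are $1$ and $1-q$. Otherwise let $\{a,b\}$ be a 2-cut, with components $D_1,\dots,D_r$. The pair is not tight, so either $ab$ is an edge or $r\ge3$. In both cases $a$ and $b$ have different colors in every good coloring.

Let $H_l$ be $G[D_l\cup\{a,b\}]$ together with the edge $ab$. It is a smaller block. We have $f_{H_l}=f_G$ on subsets of $V(H_l)$ that do not contain both $a$ and $b$.

Let $S\not\supseteq\{a,b\}$ meet $h\ge2$ of the $D_l$, and write $S_l=S\cap D_l$. If $a\in S$, then $f(S)=\sum_l f(S_l+a)$, and similarly if $b\in S$. If $a,b\notin S$, then
$$f(S)=p-h+\sum_{S_l\neq\emptyset}f(S_l),$$
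where $p\le2$ counts the components of $G-S$ meeting $\{a,b\}$. Here $p<h$, because $p=1$ if $ab$ is an edge or $h<r$.

In either case $S$ is neither an atom nor a minimal bad set. So every atom, and every minimal bad set other than $\{a,b\}$, lies in a single $H_l$.

Let $\mathcal B_l$ consist of the members of $\mathcal A$ that lie in $H_l$. Gluing colorings along $\{a,b\}$, and using $\sum_l(|V(H_l)|-2)=n-2$, gives
$$w(X)=\prod_l w(X(H_l,\mathcal B_l,\emptyset))\succeq0 .$$

**Step 3: $G$ is 3-connected.** By (5), $\mathcal A$ is saturated unless $G$ is bipartite, both sides $A,B$ are atoms, and $\mathcal A$ contains all atoms. In that case put $\mathcal A^*=\mathcal A\setminus\{A\}$ and $m=|A|=|B|$.

There are $t(q^m-q)$ colorings in $X(G,\mathcal A^*,\emptyset)$ in which $A$ is on. Hence
$$w(X)-w(X(G,\mathcal A^*,\emptyset))=1-q^{m-1}=(1-q)(1+q+\dots+q^{m-2})\in\mathcal P .\qquad∎$$

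## 6. Deletion and contraction

Deleting an edge $ij$ will produce a system that need not be admissible. The next lemma repairs this. We say that a set **separates** $i$ from $j$ if it contains neither vertex and splits $\{i,j\}$.

**Lemma 6.1.** *Let $(H,\mathcal A,\mathcal N)$ be a pair-free system on $n$ vertices, with $H-i$ and $H-j$ both 2-connected. Suppose that every marked set contains $i$ or $j$, and that each of its proper nontrivial tight subsets separates $i$ from $j$. Then*
$$w(X(H,\mathcal A,\mathcal N))\succeq w(X(H',\mathcal A',\mathcal N'))$$
*for some admissible pair-free system on $n$ vertices, where either $H'=H$ or $H'$ is not 3-connected.*

*Proof.* Repeat the following two operations as long as possible. Both preserve the hypotheses, by Lemma 2.4.

First, if a marked set is an atom, move it to $\mathcal A$. It is not a pair, since no 2-cut contains $i$ or $j$.

Second, suppose an atom $I$ is properly contained in a marked set and crosses no marked set. Then forbid $I$. To see that this lowers the weight by an element of $\mathcal P$, we check that the systems induced along $I$ satisfy (I).

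The atom $I$ separates $i$ from $j$; say $i\in C_1$ and $j\in C_2$. Let $Z\ni i$ be marked. If $Z$ misses $I$, it lies in $C_1$. If $Z$ meets $I$ and $Z\cup I$ is a face, then by (4) the set $(Z\cap I)\cup Z_1$ is tight. It is nontrivial and contains $i$, so it equals $Z$. Thus $Z$ induces at most one set, which lies in the first block and contains $i$. The same holds for $j$ and the second block. So Lemma 3.3 applies.

When the process stops, every atom $I$ inside a marked set crosses some marked set $Z$. Choose $z\in Z\cap\{i,j\}$. The part of $Z$ containing $z$ is a proper tight subset, so it is $\{z\}$.

Let $C$ be the component of $H-I$ containing $z$. A component of $C-z$ would have at most one neighbor in $I$, which is impossible because $H-z$ is 2-connected. Hence $C=\{z\}$ and $\Gamma(z)\subseteq I$.

If $I$ lies in a marked set containing $i$, independence forces $z=j$. So every marked set containing $i$ is $y$-centered, for any fixed $y\in\Gamma(j)$. Likewise, every marked set containing $j$ is $u$-centered, for any fixed $u\in\Gamma(i)$. This is condition (II). ∎

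**Proposition 6.2.** *Let $G$ be 3-connected, let $\mathcal A$ be saturated, and let $e=ij$ be any edge. Then*
$$w(X(G,\mathcal A,\emptyset))=w(X(G-e,\mathcal A',\mathcal N'))+w(X(G/e,\mathcal A'',\emptyset)),$$
*where the system on $G-e$ satisfies the hypotheses of Lemma 6.1, and $\mathcal A''$ is a set of atoms of $G/e$.*

*Proof.* Put $H=G-e$ and $K=G/e$. The graphs $H$, $K$, $H-i$ and $H-j$ are 2-connected. If $\mathcal A$ omits a side of a bipartition, call that side $A$. It contains $i$ or $j$, and it is a maximal independent set in both $G$ and $H$.

Let $\Delta$ be the family of faces of $H$ that contain no member of $\mathcal A$, and contain no tight set of $H$ that includes both $i$ and $j$. It is closed under taking subsets.

If $S\not\supseteq\{i,j\}$, then $f_H(S)=f_G(S)+1$ when $S$ separates $i$ from $j$ in $H$, and $f_H(S)=f_G(S)$ otherwise. By saturation, a nonempty face of $G$ containing no member of $\mathcal A$ is a singleton, or equals $A$, or has $f_G<0$. Neither a singleton nor $A$ separates $i$ from $j$. This gives two facts.

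**(i)** A set $S\not\supseteq\{i,j\}$ lies in $\Delta$ exactly when it is a face of $G$ containing no member of $\mathcal A$.

**(ii)** Every nontrivial tight set of $H$ that lies in $\Delta$, other than $A$, separates $i$ from $j$.

Let $X'$ be the set of colorings of $H$ whose color classes all lie in $\Delta$. By (i), those in which $i$ and $j$ have different colors form $X(G,\mathcal A,\emptyset)$. The others form a set $X''$ of colorings of $K$. Since $K$ has $n-1$ vertices,
$$w(X(G,\mathcal A,\emptyset))=w(X')+w(X'').$$

*The deletion term.* Let $\mathcal F$ be the family of minimal faces of $H$ outside $\Delta$. Each member is tight in $H$. It either belongs to $\mathcal A$ or contains both $i$ and $j$. No member is a pair, and no member separates $i$ from $j$. By (ii), every proper nontrivial tight subset of a member separates $i$ from $j$.

Let $\mathcal A'$ consist of the atoms of $H$ in $\mathcal F$, and let $\mathcal N'$ be the rest of $\mathcal F$. A member of $\mathcal N'$ has a subset separating $i$ from $j$, but does not itself separate them. So it contains $i$ or $j$.

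It remains to check that $N\in\mathcal N'$ crosses no $Z\in\mathcal F$. Suppose it does, and say $i\in N$. Then $i\notin Z$, so $Z\in\mathcal A$.

- If $N\in\mathcal A$, then $N$ and $Z$ also cross in $G$, since $H-N=G-N$. By (5) they are the two sides of $G$, contradicting saturation.
- Otherwise $i,j\in N$. Since $Z$ does not separate them, they lie in the same part of $N$. That part is a proper nontrivial tight subset which does not separate $i$ from $j$, a contradiction.

So $X'=X(H,\mathcal A',\mathcal N')$ has the required form.

*The contraction term.* Let $z$ be the new vertex of $K$, and let $\widehat S\subseteq V$ be the preimage of $S\subseteq V(K)$. Then
$$f_K(S)=f_G(S)\quad\text{if }z\notin S,\qquad f_K(S)=f_H(\widehat S)+1\quad\text{if }z\in S .$$
Hence $\widehat S\in\Delta$ implies that $S$ is a face of $K$. It suffices to show that every minimal face $N$ of $K$ with $\widehat N\notin\Delta$ is an atom. We can then let $\mathcal A''$ be the set of these faces.

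If $z\notin N$, then $N\in\mathcal A$ by (i), and $N$ is an atom of $K$.

Suppose $N=N_0+z$. By minimality of $N$, a minimal subset of $\widehat N$ outside $\Delta$ properly contains $N_0$. It is not $\widehat N$ itself, which is independent in $H$ and has $f_H(\widehat N)<0$. So we may assume it is $N_0+i$. By (i), this set is bad in $G$ or belongs to $\mathcal A$.

The set $\Gamma(j)-i$ is nonempty and disjoint from $N_0$. Therefore, for every $S\subseteq N_0$,
$$f_K(S+z)\ge f_G(S+i),$$
with equality exactly when $\Gamma(j)-i$ lies in one component of $G-S-\{i,j\}$.

For $S=N_0$ we get $0\ge f_K(N)\ge f_G(N_0+i)\ge0$. So $N_0+i\in\mathcal A$. Equality holds for $N_0$, and hence for every $S\subseteq N_0$. Thus $f_K$ on subsets of $N$ agrees with $f_G$ on the corresponding subsets of the atom $N_0+i$. So $N$ is an atom. ∎

**Proof of Theorem 3.1.** A cell in which some marked set $T$ is on has weight in $\mathcal P$ by Lemma 3.3. It remains to treat $X(G,\mathcal A,\mathcal N)$. By Lemma 2.4 we may turn all forbidden pairs into edges, so we may assume that the system is pair-free.

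Proposition 5.1(a) handles all graphs on $n$ vertices that are not 3-connected. For 3-connected graphs, use induction on the number of edges. By Proposition 5.1(b), we may assume that $\mathcal A$ is saturated and $\mathcal N=\emptyset$. Apply Proposition 6.2.

The contraction term lies in $\mathcal P$ by induction on $n$. By Lemma 6.1, the deletion term is $\succeq w(X(H',\mathcal A_1,\mathcal N_1))$ for some admissible pair-free system. Here $H'$ either is not 3-connected or has fewer edges than $G$. So the deletion term lies in $\mathcal P$ too. ∎

**Proof of Theorem B.** Only the 3-connected bound remains. We show that
$$w(X(G,\mathcal A,\emptyset))\succeq(1-q)(2-q)$$
for every 3-connected $G$ and every set $\mathcal A$ of atoms. For $K_4$ this is an equality.

By Tutte's theorem, every 3-connected graph with at least five vertices has an edge $e$ such that $G/e$ is 3-connected. Apply Propositions 5.1(b) and 6.2 with this edge. The deletion term lies in $\mathcal P$, as just shown. Hence $w(X(G,\mathcal A,\emptyset))\succeq w(X(G/e,\mathcal A'',\emptyset))$, and induction finishes the proof. ∎

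## 7. The scattering equations

We now prove Theorem C.

**Part 1.** Since $G$ is non-bipartite, $P_G(2)=0$. Therefore
$$\nu(G)=\lim_{t\to2^-}\frac{(-1)^nP_G(t)}{t(t-1)(2-t)},$$
and both inequalities follow from Theorem A.

**Part 2.** Lift each $x_a$ to a vector $p_a\in\mathbb C^2$, and put $p_{ab}=\det(p_a,p_b)$. Let $R$ be the algebra generated by all $p_{ab}$ and the inverses of the $p_e$ for edges $e$. Let $R_0$ be the subalgebra generated by the $p_e^{\pm1}$.

Every configuration has at least three distinct points, so $M_{0,G}$ is smooth, and it is the affine quotient $\operatorname{Spec}R^{\mathbb T}$ with $\mathbb T=(\mathbb C^*)^n$. The algebra $R_0^{\mathbb T}$ is generated by the generalized cross-ratios. So $\varphi$ is finite if $R$ is integral over $R_0$.

Suppose some $p_{ab}$ is not integral over $R_0$. Then the field of rational functions in the vectors has a discrete valuation ring $\mathcal O$ that contains $R_0$ but not $p_{ab}$. Each edge $ij$ gives a lattice $\Lambda_{ij}=\mathcal Op_i+\mathcal Op_j$ of unit determinant. These lattices are not all equal, since $p_{ab}\notin\mathcal O$.

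Choose one of them, $\Lambda$, that is a leaf of the subtree they span in the Bruhat–Tits tree. Let $\Lambda^-\subset\Lambda$ be the sublattice of colength one representing its neighbor in that subtree. By elementary divisors, $\Lambda\cap\Lambda'\subseteq\Lambda^-$ for every other edge lattice $\Lambda'$.

Color an edge red if its lattice is $\Lambda$, and blue otherwise. Let $I$ be the set of vertices meeting both colors. For $i\in I$ we have $p_i\in\Lambda^-$. So $p_{ij}$ is a non-unit for $i,j\in I$, and $I$ is independent. Every edge thus has an end outside $I$, and both colors occur. Hence $G-I$ is disconnected.

Conversely, let $I$ be an independent cutset. Some component of $G-I$ contains an edge, since $G$ is non-bipartite. Place $I$ at $\infty$ and all other vertices at distinct finite points. Translating a different component gives a curve in $M_{0,G}$ on which $\varphi$ is constant. So $\varphi$ is not finite.

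Now assume $\varphi$ is finite. We count critical points by the standard logarithmic argument; compare [5]. Take a smooth compactification of $M_{0,G}$ with simple normal crossings boundary $D$. Since $\varphi$ is proper, some cross-ratio has a zero or pole along each component of $D$.

For generic $s$, the differential of the potential therefore has nonzero residue along every component of $D$. As a section of $\Omega^1(\log D)$, it has no zero on $D$. Its zero scheme is complete and affine, hence finite. Its length is
$$\int c_{n-3}\bigl(\Omega^1(\log D)\bigr)=(-1)^{n-3}\chi(M_{0,G})=\nu(G),$$
where the last equality is [13, Corollary F].

Conjecture 7.1 of [1] assumes that $\varphi$ embeds $\mathcal M_{0,n}$ and that $\mathcal M_G$ is smooth. Under these assumptions, [1, Theorem 5.3] gives $\mu(G)=(-1)^{n-3}\chi(\mathcal M_G)$. The map $M_{0,G}\to\mathcal M_G$ is finite and birational with normal target, so it is an isomorphism. Thus $\mu(G)=\nu(G)$, which is the conjectured value.

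**Part 3.** A spanning 2-tree is built from an edge by repeatedly joining a new vertex $k$ to both ends of an existing edge $ij$. The identity $p_{ij}p_k=p_{kj}p_i+p_{ik}p_j$ shows inductively that every $p_k$ is an $R_0$-linear combination of the first two vectors. Hence $R=R_0$, and $\varphi$ is a closed embedding. As above, $\mu(G)=\nu(G)$.

The bipyramid over the cycle $C_m$, with $m=n-2$, has a spanning 2-tree. Its chromatic polynomial is
$$P_G(t)=tP_{C_m}(t-1)+t(t-1)P_{C_m}(t-2),\qquad P_{C_m}(z)=(z-1)^m+(-1)^m(z-1).$$
This gives $P_G'(2)=2(-1)^{m-1}(m-2)$, so $\mu(G)=n-4$. ∎
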